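\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\lie}{\mathfrak{l}}
\newcommand{\nil}{\mathfrak{n}}
\newcommand{\Ger}{\mathsf{Ger}}
\newcommand{\Br}{\mathsf{Br}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Non-commutativity of Hochschild cochains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Kontsevich's theorem on the Hochschild cohomology ring of a smooth projective variety fails at the level of dg algebras. For canonically polarized varieties the failure begins exactly in dimension four.
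\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth connected projective variety over $\C$. The following Theorem was announced by M. Kontsevich \cite{kontsevich} and proven by Calaque and Van den Bergh \cite{cv1}.

\begin{thm}[Kontsevich Isomorphism Theorem]
\label{thm:kontsevich}
The Hochschild--Kostant--Rosenberg map, twisted by the square root of the Todd class, is an isomorphism of graded algebras
\[
\bigoplus_{p,q} H^q(X,\wedge^pT_X)\to \Ext^\bullet_{X\times X}(\OO_\Delta,\OO_\Delta).
\]
\end{thm}

The two sides are the cohomologies of the dg algebras
\[
P(X)=R\Gamma(X,\wedge^\bullet T_X), \qquad C(X)=\RHom_{X\times X}(\OO_\Delta,\OO_\Delta).
\]
The first one is commutative, and is modelled by the Dolbeault algebra of polyvector fields. The second one is the algebra of Hochschild cochains with the cup product. The cochain version of Theorem \ref{thm:kontsevich} would assert that $P(X)$ and $C(X)$ are quasi-isomorphic as dg algebras. We show that this is false, in a strong sense. Say that a dg algebra \emph{has a commutative model} if it is $A_\infty$-quasi-isomorphic to some graded commutative dg algebra.

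\begin{thm}
\label{thm:cover}
Let $n\geq 4$ and $k$ be integers with $2k\geq n+1$ and $(n+1)(3k-2)\geq 14k$. If $2k=n+1$, assume $n\geq 7$. Let $X$ be the triple cover of $\PP^n$ with equation
\[
y^3+x_0^{3k}+\dots+x_n^{3k}=0.
\]
Then $C(X)$ has no commutative model.
\end{thm}

The canonical bundle of $X$ is $\OO(2k-n-1)$. So there are canonically polarized counterexamples in every dimension $n\geq 4$, and Calabi--Yau counterexamples in every odd dimension $n\geq 7$. The latter exist although the dg Lie algebra of polyvector fields on a Calabi--Yau manifold is homotopy abelian \cite{bk}. In the canonically polarized case, the bound on the dimension is optimal.

\begin{thm}
\label{thm:low}
Suppose that $\dim X\leq 3$ and $H^0(X,T_X)=H^0(X,\wedge^2T_X)=0$. Then $C(X)$ and $P(X)$ are quasi-isomorphic as dg algebras. This applies to all canonically polarized varieties of dimension at most $3$, and to all Calabi--Yau threefolds with $H^1(X,\OO_X)=0$.
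\end{thm}

We do not claim that this quasi-isomorphism induces the particular map of Theorem \ref{thm:kontsevich}. In the presence of vector fields, counterexamples appear already in dimension two, the simplest being $\PP^2$.

\begin{thm}
\label{thm:herm}
Let $X$ be a Hermitian symmetric space of compact type, for example a projective space, a quadric or a Grassmannian. If $X$ is a product of projective lines, then $C(X)$ and $P(X)$ are quasi-isomorphic. In all other cases $C(X)$ has no commutative model.
\end{thm}

The closest earlier results concern universal formulas. Alm \cite{alm1,alm2} found a non-trivial universal $A_\infty$-deformation of the product of a Gerstenhaber algebra, and deduced that the Duflo isomorphism has no universal $A_\infty$-lift. See also M. Felder \cite{felder}. Turchin and Willwacher \cite{tw} proved that the map of operads $E_1\to E_2$ is not formal. These results do not decide the question for any given variety, since a universal obstruction may vanish there, and a quasi-isomorphism need not be given by a universal formula. Theorem \ref{thm:low} is an instance of such vanishing.

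We use the formality theorem of Dolgushev, Tamarkin and Tsygan \cite{dtt} to present $C(X)$ as a deformation of $P(X)$ of Alm's type. The main work is to detect this deformation by invariants of the dg algebra alone. For Theorem \ref{thm:cover} the invariant is a sixfold Massey power, which we compute with a matrix factorization. For Theorem \ref{thm:herm} it is the algebra governing noncommutative deformations of $\OO_\Delta$.

\subsection{Structure of the paper}
Section \ref{sec:hoch} collects the known results on Hochschild cochains that we need.
Section \ref{sec:ainfty} fixes notation for $A_\infty$-algebras and gives two necessary conditions for a commutative model to exist.
Section \ref{sec:model} constructs a minimal model of $C(X)$.
Theorems \ref{thm:cover}, \ref{thm:low} and \ref{thm:herm} are proven in sections \ref{sec:cover}, \ref{sec:low} and \ref{sec:herm}.
Section \ref{sec:appl} draws a consequence for $E_3$-structures.

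\section{Hochschild Cochains and Polyvector Fields}
\label{sec:hoch}
\subsection{Derived Global Sections}
We take for $R\Gamma$ the Thom--Sullivan totalization of the Godement resolution \cite{navarro}. This functor preserves quasi-isomorphisms and is lax symmetric monoidal. Hence it sends sheaves of algebras over a dg operad to algebras over the same operad.

Let $T_{poly}=\wedge^\bullet T_X$, with the wedge product and the Schouten bracket. Then $P(X)=R\Gamma(X,T_{poly})$ is a dg Gerstenhaber algebra. It is bigraded by the polyvector degree $p\geq 0$ and the cohomological degree $q\geq 0$. The differential has bidegree $(0,1)$ and the bracket has bidegree $(-1,0)$.

\subsection{Polydifferential Operators}
Let $D_{poly}$ be the sheaf of normalized polydifferential Hochschild cochains. It acts by cap product on the completed bar resolution of $\OO_\Delta$. This gives a morphism $R\Gamma(X,D_{poly})\to C(X)$ in the homotopy category of dg algebras, which is a quasi-isomorphism by \cite{yekutieli}. We identify the two algebras.

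Let $I$ be the ideal of the diagonal. View a class in $H^q(X,T_X)$ as a morphism $\Omega_X\to\OO_X[q]$. Its image under the Hochschild--Kostant--Rosenberg (HKR) map is, up to sign, its composite with the class of the extension
\begin{equation}
\label{equ:atiyah}
0\to \Delta_*\Omega_X\to \OO_{X\times X}/I^2\to\OO_\Delta\to 0,
\end{equation}
see \cite{caldararu}.

The cup product and the braces make $D_{poly}$ a sheaf of algebras over the braces operad $\Br$. The cohomology of $\Br$ is the Gerstenhaber operad $\Ger$. We use the following global form of Tamarkin's formality theorem.

\begin{thm}[Dolgushev--Tamarkin--Tsygan \cite{dtt}, see also \cite{cv2}]
\label{thm:dtt}
There is a quasi-isomorphism of dg operads $\Ger_\infty\to\Br$, inducing the identity of $\Ger$, with the following property. For every smooth variety, $D_{poly}$ and $T_{poly}$ are connected by a chain of quasi-isomorphisms of sheaves of $\Ger_\infty$-algebras, which induces the HKR isomorphism on cohomology sheaves.
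\end{thm}

Here $\Ger_\infty$ acts on $T_{poly}$ through the projection $\Ger_\infty\to\Ger$.

\section{$A_\infty$ algebras}
\label{sec:ainfty}
We write $m_r$ for the operations of an $A_\infty$-algebra, with the sign conventions of the bar construction. Units play no role except in section \ref{sec:low}. For homotopy transfer and the uniqueness of minimal models we refer to \cite{lv}.

Let $A$ be an $A_\infty$-algebra and $N$ a nilpotent graded associative algebra. The \emph{curvature} of an element $\gamma\in A\otimes N$ of degree $1$ is
\[
F(\gamma)=\sum_{r\geq 1} m_r(\gamma,\dots,\gamma).
\]
For a dg algebra this is $d\gamma+\gamma^2$. We call $\gamma$ a \emph{Maurer--Cartan element} if $F(\gamma)=0$. If $\phi:A\to A'$ is an $A_\infty$-morphism, put $\phi_*\gamma=\sum_r\phi_r(\gamma,\dots,\gamma)$. Then
\begin{equation}
\label{equ:push}
F(\phi_*\gamma)=\sum_{r}\sum_{i=1}^r\phi_r(\gamma,\dots,F(\gamma),\dots,\gamma),
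\end{equation}
with $F(\gamma)$ in the $i$-th slot.

\begin{defi}
\label{def:R}
Let $H$ be a minimal $A_\infty$-algebra with $\dim H^1<\infty$. Let $T$ be the tensor algebra of $(H^1)^*$ modulo tensors of length at least $5$. We define $R(H)$ to be the quotient of $T$ by the ideal generated by the elements
\[
\omega\circ m_2+\omega\circ m_3+\omega\circ m_4, \qquad \omega\in (H^2)^*,
\]
where each $m_r$ is restricted to $(H^1)^{\otimes r}$. Its augmentation ideal is denoted by $\mm$.
\end{defi}

If $N$ lies in degree $0$ and $N^5=0$, then homomorphisms $\mm\to N$ are the same as Maurer--Cartan elements of $H\otimes N$. Hence $A_\infty$-isomorphic minimal algebras have isomorphic algebras $R(H)$.

\subsection{Special case: commutative algebras}
Let $\lambda$ be a variable of degree $-1$ and let $\C[\lambda]$ be the free associative algebra on it, so that $\lambda^2\neq 0$. Put $N_0=\lambda\C[\lambda]/(\lambda^7)$. The first Lemma expresses the vanishing of a Massey power in the sense of Kraines \cite{kraines}.

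\begin{lemma}
\label{lem:power}
Suppose that $A$ has a commutative model, and let $a\in H^2(A)$ satisfy $a^2=0$. Then $A\otimes N_0$ has a Maurer--Cartan element whose coefficient of $\lambda$ represents $a$.
\end{lemma}
\begin{proof}
By \eqref{equ:push} we may assume that $A$ is a commutative dg algebra. Choose a cocycle $a$ in the given class and an element $b$ with $db=a^2$. Since $b$ is odd, $b^2=0$. Then $\gamma=a\lambda-b\lambda^2$ has curvature
\[
(a^2-db)\lambda^2+(ab-ba)\lambda^3+b^2\lambda^4=0.\qedhere
\]
\end{proof}

The second Lemma rests on the Poincar\'e--Birkhoff--Witt retraction of an enveloping algebra onto its Lie algebra. This retraction was used to compare commutative and associative homotopy types in \cite{saleh,cprw}.

\begin{lemma}
\label{lem:levi}
Let $H$ be as in Definition \ref{def:R}, and suppose that it has a commutative model. Let a semisimple Lie algebra $\g$ act on $R=R(H)$ by derivations preserving $\mm$, faithfully on $\mm/\mm^2$. Then there is a $\g$-stable Lie subalgebra $\lie\subset\mm$ which surjects onto $\mm/\mm^2$, and whose lower central series is given by $\lie^{(j)}=\lie\cap\mm^j$.
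\end{lemma}
\begin{proof}
The algebra $H$ is isomorphic to a minimal $A_\infty$-algebra whose operations vanish on shuffle products \cite{cg}. For such an algebra the relations in Definition \ref{def:R} are Lie polynomials. Hence $R\cong U(\lie)/\mm^5$ for a finite dimensional Lie algebra $\lie$ with $\lie^{(5)}=0$.

Let $\pi:U(\lie)\cong S(\lie)\to\lie$ be the projection defined by symmetrization. It commutes with $\ad\lie$, and $\pi(x_1\cdots x_j)$ is a multilinear Lie polynomial in $x_1,\dots,x_j\in\lie$. So $\pi$ descends to $R$ and maps $\mm^j$ into $\lie^{(j)}$. It follows that $\lie$ embeds into $R$, and that $\lie\cap\mm^j=\lie^{(j)}$.

It remains to make $\lie$ stable under $\g$. Let $\mathfrak a$ be the Lie algebra of those derivations of $R$ which preserve $\mm$ and act on $\mm/\mm^2$ as some element of $\g$ does. Then $\mathfrak a=\g\ltimes\mathfrak u$, where the nilpotent ideal $\mathfrak u$ consists of the derivations sending $\mm$ to $\mm^2$.

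For $D\in\mathfrak a$, the map $\pi D|_{\lie}$ is a derivation of $\lie$, because $\pi$ commutes with $\ad \lie$. It extends to a derivation of $R$ which agrees with $D$ on $\mm/\mm^2$. Thus the stabilizer of $\lie$ in $\mathfrak a$ surjects onto $\g$, and so contains a Levi subalgebra $\g'$ of $\mathfrak a$. By Malcev's theorem, $\g=\sigma\g'\sigma^{-1}$ for some automorphism $\sigma\in\exp\mathfrak u$ of $R$. We replace $\lie$ by $\sigma(\lie)$.
\end{proof}

\section{The Corrected Wedge Product}
\label{sec:model}
\subsection{$A_\infty$-structures in an operad}
An \emph{$A_\infty$-structure in a dg operad $\mathsf O$} is a sequence of elements $\mu_r\in\mathsf O(r)$ of degree $2-r$, for $r\geq 2$, satisfying the $A_\infty$-relations. Equivalently, it is a Maurer--Cartan element of the dg Lie algebra $\prod_{r\geq 2}\mathsf O(r)[1-r]$, which is complete for the filtration by arity. We need two standard facts.
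\begin{enumerate}
\item Gauge equivalent structures induce $A_\infty$-isomorphic structures on every $\mathsf O$-algebra, by an isomorphism with linear part the identity \cite{dsv}.
\item A quasi-isomorphism of operads induces a bijection on gauge equivalence classes. This is the filtered Goldman--Millson theorem \cite{dr}.
\end{enumerate}

The cup product is an $A_\infty$-structure in $\Br$. Using (2), lift it up to gauge equivalence along the morphism of Theorem \ref{thm:dtt}, and project the lift to $\Ger$. We obtain an $A_\infty$-structure $\mu$ in $\Ger$, independent of $X$, in which $\mu_2$ is the commutative product. For degree reasons, every term of $\mu_r$ contains exactly $r-2$ brackets. The following normal form matches the structure found by Alm \cite{alm1}.

\begin{lemma}
\label{lem:normal}
We have $\mu_3=0$. After a gauge transformation, there is a constant $\kappa\in\C$ such that, up to the Koszul sign,
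\[
\mu_4(a_1,a_2,a_3,a_4)=\kappa\,[a_1,a_3]\,[a_2,a_4].
\]
\end{lemma}
\begin{proof}
The product and the insertion of a unit make $\Ger(\bullet)$ a cosimplicial vector space, graded by the number of brackets. Let $\delta$ be its differential. The normalized subcomplex is spanned by the products of Lie words that have no factor of length one. Every cocycle is cohomologous to a normalized one.

The $A_\infty$-relation in arity $4$ says $\delta\mu_3=0$. There is no nonzero normalized element with one bracket in arity $3$. So $\mu_3$ is the coboundary of a multiple of $[a_1,a_2]$, which vanishes by the Leibniz rule.

The relation in arity $5$ now says $\delta\mu_4=0$. Gauge transformations of arity $3$ change $\mu_4$ by arbitrary coboundaries, so we may assume that $\mu_4$ is normalized. Use the usual graph notation, in which anticommuting symbols $\eta_{ij}$ stand for brackets between the inputs $i$ and $j$. Then $\mu_4$ is a combination of $\eta_{12}\eta_{34}$, $\eta_{13}\eta_{24}$ and $\eta_{23}\eta_{14}$. The two basic Lie words of length three have coboundaries
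\begin{align*}
\delta\bigl(\eta_{12}(\eta_{13}+\eta_{23})\bigr)&=\eta_{12}\eta_{34}-\eta_{23}\eta_{14},\\
\delta\bigl(\eta_{23}(\eta_{12}+\eta_{13})\bigr)&=-\eta_{12}\eta_{34}-\eta_{23}\eta_{14}.
\end{align*}
Hence the first and the third term can be removed.
\end{proof}

We will see in section \ref{sec:kappa} that $\kappa\neq 0$. This is not used before.

\subsection{The minimal model}
\begin{prop}
\label{prop:model}
The dg algebra $C(X)$ has a minimal model
\[
H=\bigoplus_{p,q}H^q(X,\wedge^pT_X),\qquad m_r=m_r^{(0)}+\sum_{w=2}^{r-2}m_r^{(w)},
\]
with the following properties.
\begin{enumerate}
\item The operation $m_r^{(w)}$ lowers the total polyvector degree by $w$. If $\kappa=0$, then $m_r^{(2)}=0$.
\item The operations $m_r^{(0)}$ form a minimal model of $P(X)$. In particular, $m_2$ is the wedge product.
\item On inputs with $q=0$ one has $m_r=\mu_r$.
\item If $H^2=H^1(X,T_X)$, then the identification of $H^2$ with $H^2(C(X))$ is the HKR map.
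\end{enumerate}
\end{prop}
\begin{proof}
Apply $R\Gamma$ to the chain of Theorem \ref{thm:dtt}. By the construction of $\mu$ and fact (1), $C(X)$ is $A_\infty$-quasi-isomorphic to $P(X)$ equipped with the operations $\mu_r$.

Transfer this structure to cohomology along a contraction which preserves $p$. The operation $m_r$ is a sum over planar trees, with vertices decorated by the $\mu_j$ and internal edges by the homotopy. Let $m_r^{(w)}$ be the part with $w$ brackets in total. Since $\mu_3=0$, the value $w=1$ does not occur, and $w=2$ requires a vertex $\mu_4$. This gives (1) and (2).

The homotopy lowers $q$, so it kills elements with $q=0$. This gives (3). Under the hypothesis of (4), the map on $H^2$ is determined by the map on the first cohomology sheaf, which is the HKR map.
\end{proof}

\section{The proof of Theorem \ref{thm:cover}}
\label{sec:cover}
We will exhibit a class $a\in H^2$ with $a^2=0$ which violates the conclusion of Lemma \ref{lem:power}. The argument has two parts.
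\begin{enumerate}
\item We construct a family of approximate Maurer--Cartan elements starting with $a\lambda$, all with the same nonzero curvature in order $\lambda^6$.
\item We show that an exact solution would be so close to a member of this family that the curvature could not cancel.
\end{enumerate}

Put $d=3k$, $B=\C[x_0,\dots,x_n]$, $f=\sum_i x_i^d$ and $W=y^3+f$. The $x_i$ have weight $1$ and $y$ has weight $k$. The Jacobian ring of $W$ is
\[
\Jac(W)=\Jac(f)\otimes\C[y]/(y^2).
\]
We write $J_p$ for its part of weight $pd$. Let $e\in H^1(X,T_X(-d))$ be the class of the normal bundle sequence of $X$ in the weighted projective space.

\subsection{The cohomology ring}
The following description is of the kind introduced by Griffiths. We include the proof to have the exact range of degrees.

\begin{lemma}
\label{lem:jac}
For $1\leq p\leq n$, the map $g\mapsto ge^p$ embeds $J_p$ into $H^p(X,\wedge^pT_X)$. If $q<n$ and $p+q\leq 6$, then $H^q(X,\wedge^pT_X)$ equals $J_p$ for $q=p$, and vanishes for $q\neq p$.
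\end{lemma}
\begin{proof}
For $p=0$, note that $\OO_X$ pushes forward to a sum of line bundles on $\PP^n$. Now let $1\leq p\leq n$.

Let $\mathbf P$ be the weighted projective stack with coordinates $x_0,\dots,x_n,y$. The smooth hypersurface $X$ avoids its stacky point. Put $\mathcal V=\OO(1)^{n+1}\oplus\OO(k)$. The kernel $\mathcal L$ of the surjection $dW:\mathcal V\to\OO(d)$ is isomorphic to $T_{\mathbf P}(-\log X)$. There is an exact sequence
\[
0\to\wedge^p\mathcal L\to\wedge^p\mathcal V\to(\wedge^{p-1}\mathcal V)(d)\to\dots\to\OO(pd)\to 0.
\]
The terms after the first have no higher cohomology. Their global sections form a piece of the Koszul complex of the partial derivatives of $W$, which are a regular sequence. The preceding term $H^0((\wedge^{p+1}\mathcal V)(-d))$ of that Koszul complex is zero, because $k+p<3k$. So $H^q(\wedge^p\mathcal L)$ is $J_p$ for $q=p$, and zero otherwise.

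Next we use the sequence
\[
0\to(\wedge^pT_{\mathbf P})(-d)\to\wedge^p\mathcal L\to\wedge^pT_X\to0.
\]
The induced map $J_p\to H^p(X,\wedge^pT_X)$ is $g\mapsto ge^p$, up to a nonzero constant. The first sheaf is $\Omega_{\mathbf P}^{n+1-p}(n+1-2k)$. By Bott's formula \cite{dolgachev}, its cohomology in degrees $0<q\leq n$ vanishes, unless $2k=n+1$ and $q=n+1-p$. In that case the group $H^q(\Omega^q_{\mathbf P})$ is spanned by $c_1(\OO(X))^q$, which maps to zero in $H^q(\Omega^q_{\mathbf P}(\log X))=H^q(\wedge^p\mathcal L)$. This proves injectivity.

For $q<n$, the map $H^q(\wedge^p\mathcal L)\to H^q(\wedge^pT_X)$ is surjective unless $2k=n+1$ and $p+q=n$. This exception does not occur for $p+q\leq 6$, since then $n\geq 7$.
\end{proof}

Put
\[
u=(x_0+\dots+x_n)^{2k},\qquad a=yu\in J_1=H^2.
\]
Then $a^2=0$. The ring $\Jac(f)$ is the cohomology ring of $(\PP^{3k-2})^{n+1}$, a variety of dimension at least $14k$. So $u^6\neq 0$ in $\Jac(f)$, and by the hard Lefschetz theorem multiplication by $u$ is injective in weight $6k$. It follows that
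\begin{equation}
\label{equ:lefschetz}
\{b\in J_2\mid ab=0\}=y\cdot\Jac(f)_{5k}, \qquad u^6\notin aJ_3.
\end{equation}

\subsection{A map from a Clifford algebra}
Let $A=B[y]/(W)$ and $Q=A\otimes_BA$. Write $y,y'$ for the two copies of $y$ in $Q$, and put
\[
s=y-y',\qquad z=\tfrac12(y+y'),\qquad s'=y^2+yy'+y'^2=3z^2+\tfrac14s^2.
\]
Then $Q=A[y']/(ss')$, and the $Q$-module $A=Q/(s)$ has the periodic free resolution
\[
K=\bigl(\cdots\xrightarrow{s}Q(-d)\xrightarrow{s'}Q(-k)\xrightarrow{s}Q\bigr),
\]
as in \cite{eisenbud}. Write $K=\bigoplus_{j\geq 0}Q[\xi]\,t^{-j}$. Here $\xi$ is an exterior variable of degree $-1$ and weight $k$, and $t$ has degree $2$ and weight $-d$. We let $t$ act as the shift, killing the summand $j=0$. With $\p=\p/\p\xi$, the differential of $K$ is
\[
D=s\,\p+s't\,\xi.
\]
The operators $\xi$ and $\p$ commute with $t$ and satisfy $\xi^2=\p^2=0$ and $\xi\p+\p\xi=1$.

Let $E$ be the dg algebra of weight zero endomorphisms of $K$. Graded $Q$-modules define sheaves on the closed subscheme $Z=X\times_{\PP^n}X$ of $X\times X$. This gives an exact functor to sheaves on $X\times X$, which sends $A$ to $\OO_\Delta$. It induces an $A_\infty$-morphism from $E$ to $C(X)$, and hence one to the minimal model,
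\[
\phi:E\to H.
\]

\begin{lemma}
\label{lem:class}
For a suitable choice of the sign of $e$, one has $\phi_1(gt^p)=\bar g\in J_p$ for all $1\leq p\leq 4$ and all $g\in Q$ of weight $pd$. Here $\bar g$ is obtained by setting $y'=y$.
\end{lemma}
\begin{proof}
Since $s=[D,\xi]$, the class of $gt^p$ depends only on the image of $g$ in $A$. The space $A_{pd}$ is spanned by products of elements of $A_d$, and $\phi_1$ is multiplicative on cohomology. So it suffices to treat $p=1$. The operator $t$ represents the extension
\begin{equation}
\label{equ:ext1}
0\to\OO_\Delta(-d)\xrightarrow{s'}\OO_Z(-k)\xrightarrow{s}\OO_Z\to\OO_\Delta\to 0.
\end{equation}

Let $M\supset X$ be the total space of $\OO_{\PP^n}(k)$, and let $\mathcal J$ be the ideal of $\Delta$ in $X\times M$. Restricting $0\to\mathcal J\to\OO_{X\times M}\to\OO_\Delta\to0$ to the divisor $X\times X$ gives an exact sequence
\begin{equation}
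\label{equ:ext2}
0\to\OO_\Delta(-d)\to\mathcal J|_{X\times X}\to\OO_{X\times X}\to\OO_\Delta\to 0.
\end{equation}
On $X\times_{\PP^n}M$, the ideal of $\Delta$ is generated by $s$, and the divisor has equation $ss'=0$. So \eqref{equ:ext2} maps to \eqref{equ:ext1}, by $\pm1$ on the outer terms. It also maps, by the identity on the outer terms, to
\[
0\to\OO_\Delta(-d)\to\mathcal J/\mathcal J^2\to\OO_{X\times X}/I^2\to\OO_\Delta\to 0.
\]
Since $\mathcal J/\mathcal J^2=\Omega_M|_X$, this is the splice of the conormal sequence of $X$ with \eqref{equ:atiyah}. Hence $gt$ maps to the HKR image of $\pm\bar ge$. Now apply Proposition \ref{prop:model} (4).
\end{proof}

\subsection{Approximate solutions}
For $v\in B$ of weight $5k$, put
\[
\tilde u=u+vt\lambda^2,\qquad \epsilon=\tilde u^2t\lambda^2.
\]
These elements have degree $0$ and weights $2k$ and $k$. They commute with $\xi$, $\p$ and $\lambda$. Define
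\[
D_v=\Bigl(s-\frac\epsilon3\Bigr)\p+\Bigl(3z^2+\frac14\Bigl(s^2+\frac{s\epsilon}3+\frac{\epsilon^2}9\Bigr)\Bigr)t\,\xi+z\tilde ut\lambda.
\]
Then $D_v-D$ is an element of $E\otimes N_0$ of degree $1$, and its curvature is $D_v^2$. Since $\lambda$ anticommutes with $\xi$ and $\p$, we find
\begin{align*}
D_v^2&=t\Bigl(3z^2\Bigl(s-\frac\epsilon3\Bigr)+\frac14\Bigl(s^3-\frac{\epsilon^3}{27}\Bigr)+z^2\epsilon\Bigr)\\
&=t\Bigl(ss'-\frac{\epsilon^3}{108}\Bigr)=-\frac{1}{108}u^6t^4\lambda^6,
\end{align*}
using $ss'=0$ and $\lambda^7=0$. Moreover $D_v\equiv D+zut\lambda$ modulo $\lambda^2$, and $D_v\equiv D_0+zvt^2\lambda^3$ modulo $\lambda^4$.

Let $\gamma_v=\phi_*(D_v-D)\in H\otimes N_0$. By \eqref{equ:push} and Lemma \ref{lem:class},
\begin{equation}
\label{equ:approx}
\begin{gathered}
F(\gamma_v)=-\tfrac1{108}u^6\lambda^6,\\
\gamma_v\equiv a\lambda \bmod \lambda^2,\qquad \gamma_v\equiv\gamma_0+yv\lambda^3 \bmod \lambda^4.
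\end{gathered}
\end{equation}

\subsection{There is no exact solution}
Consider any element $\gamma=\sum_{j=1}^6a_j\lambda^j\in H\otimes N_0$ of degree $1$ with $a_1=a$. Then $a_j\in H^{j+1}$. The coefficient $a_6$ does not enter $F(\gamma)$, because $m_1=0$. By Lemma \ref{lem:jac}, the components of $a_2,\dots,a_5$ are of three kinds:
\begin{itemize}
\item a component $b\in J_2$ of $a_3$;
\item a component $c\in J_3$ of $a_5$;
\item components with $q=n$.
\end{itemize}

Every component of $a_j$ with $j\leq 5$ has $p\leq j$. One of the third kind has $p=j+1-n\leq j-3$. By Proposition \ref{prop:model} (1), a term of order $\lambda^i$ in $F(\gamma)$ which involves a component of the third kind therefore has $p\leq i-3$.

Let $F_4$ be the part with $p=3$ of the coefficient of $\lambda^4$ in $F(\gamma)$. Let $F_6$ be the part with $p=4$ of the coefficient of $\lambda^6$. By the above estimate, components of the third kind contribute to neither. Hence
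\begin{equation}
\label{equ:F46}
F_4=2ab+\Theta_4,\qquad F_6=2ac+\Theta_6(b),
\end{equation}
where $\Theta_4$ depends only on $a$, and $\Theta_6(b)$ only on $a$ and $b$.

Let $b_v$ and $c_v$ be the components of $\gamma_v$. By \eqref{equ:approx} we have $b_v=b_0+yv$ and
\[
2ab_0+\Theta_4=0,\qquad 2ac_v+\Theta_6(b_v)=-\tfrac1{108}u^6.
\]
Now suppose that $\gamma$ is a Maurer--Cartan element. The equation $F_4=0$ gives $a(b-b_0)=0$. By \eqref{equ:lefschetz}, $b=b_v$ for some $v$. The equation $F_6=0$ then gives
\[
2a(c-c_v)=\tfrac1{108}u^6
\]
in $H^4(X,\wedge^4T_X)$, and hence in $J_4$ by Lemma \ref{lem:jac}. This contradicts \eqref{equ:lefschetz}. By Lemma \ref{lem:power}, $C(X)$ has no commutative model. \qed

\section{The proof of Theorem \ref{thm:low}}
\label{sec:low}
Let $H^+\subset H$ be the part of positive total degree. It is closed under all $m_r^{(w)}$, since these send $(H^+)^{\otimes r}$ to degrees at least $2$.

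\begin{lemma}
\label{lem:plus}
If $m_r^{(w)}$ vanishes on $H^+$ for all $w>0$, then $C(X)$ and $P(X)$ are quasi-isomorphic as unital dg algebras.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:model}, one and the same $A_\infty$-algebra $H^+$ has $A_\infty$-morphisms to $C(X)$ and to $P(X)$, which are isomorphisms on cohomology in positive degrees. They extend to strictly unital morphisms from the unitalization $\C\oplus H^+$. These are quasi-isomorphisms, because $H^0=\C$.
\end{proof}

Apply $m_r^{(w)}$ to inputs of bidegrees $(p_i,q_i)$. The result has total degree $\sum_i(p_i+q_i)+2-r$ and polyvector degree $\sum_ip_i-w$. So its cohomological degree is
\begin{equation}
\label{equ:count}
q=2+w+\sum_{i=1}^r(q_i-1).
\end{equation}
Let $X$ be as in Theorem \ref{thm:low}, let $w\geq 2$, and take inputs from $H^+$. If all $q_i\geq 1$, then $q\geq 4>\dim X$, and the result is zero.

An input with $q_i=0$ can exist only if $\dim X=3$ and $X$ has a nonzero trivector field. In this case $H^0(X,\Omega_X)=0$, since contraction with a nonzero one-form would give a nonzero bivector field. Hence $H^1(X,\OO_X)=0$ and $H^1=0$. All inputs then have degree at least $2$, and one of them has degree $3$. Since $r\geq w+2\geq 4$, the result has degree at least $7$, and vanishes again. So Lemma \ref{lem:plus} applies.

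Finally we check the hypotheses in the two special cases. If $K_X$ is ample, then $H^0(X,\wedge^pT_X)=0$ for all $p>0$, by the Akizuki--Nakano vanishing theorem. For a Calabi--Yau threefold, $h^0(T_X)$ and $h^0(\wedge^2T_X)$ both equal $h^1(\OO_X)$, by Hodge symmetry and Serre duality. \qed

\section{The proof of Theorem \ref{thm:herm}}
\label{sec:herm}
For $X=\PP^1$, the algebra $H$ vanishes in degrees at least $2$, so Lemma \ref{lem:plus} applies. Products of lines follow by the K\"unneth formula. From now on, $X$ has an irreducible factor of dimension at least $2$.

\subsection{The constant $\kappa$ is not zero}
\label{sec:kappa}
Suppose that $\kappa=0$. By Proposition \ref{prop:model} (1), all corrections $m_r^{(w)}$ then have $w\geq 3$, for every variety. On a canonically polarized fourfold all classes in $H^+$ have $q_i\geq 1$, so \eqref{equ:count} gives $q\geq 5$. By Lemma \ref{lem:plus}, the Hochschild cochains of every such fourfold would have a commutative model. This contradicts Theorem \ref{thm:cover} for $n=4$, $k=10$. Hence $\kappa\neq 0$.

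\subsection{The quartic relations}
The Lie algebra $\g=H^0(X,T_X)$ is semisimple, and $H^1=\g$. We identify $\g^*$ with $\g$ by the Killing form $\langle\cdot,\cdot\rangle$, and choose an orthonormal basis $(b_i)$. A point of $X$ gives a grading $\g=\g_{-1}\oplus\g_0\oplus\g_1$, and the cotangent space at that point is the abelian subalgebra $\nil=\g_1$.

Write $t_x$, $x\in\g$, for the generators of the algebra $T$ of Definition \ref{def:R}. By Proposition \ref{prop:model} (3), the operations on $H^1$ are the $\mu_r$, with values in $H^0(X,\wedge^2T_X)$. The dual of that space is spanned by evaluations on pairs of cotangent vectors. By Lemma \ref{lem:normal}, $R=R(H)$ is therefore the quotient of $T$ by the relations
\begin{equation}
\label{equ:rel}
[t_x,t_y]+\kappa'\nu(x,y),
\end{equation}
where $x,y$ lie in a common conjugate of $\nil$, $\kappa'=\pm\kappa$, and
\[
\nu(x,y)=\sum_{i,j}t_{b_i}t_{b_j}\bigl(t_{[x,b_i]}t_{[y,b_j]}-t_{[y,b_i]}t_{[x,b_j]}\bigr).
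\]
Both terms of \eqref{equ:rel} are linear and $\g$-equivariant in $x\wedge y$. So $\g$ acts on $R$ by derivations.

Let $\rho$ be the homomorphism from the full tensor algebra to $U(\g)$ given by $t_x\mapsto x$. The cubic polynomial in the next proof is the one that appears in Drinfeld's presentation of the Yangian \cite{drinfeld}.

\begin{lemma}
\label{lem:cubic}
There are root vectors $x,y\in\nil$ with $\rho(\nu(x,y))\neq 0$.
\end{lemma}
\begin{proof}
The tensor $\sum_ib_i\otimes[x,b_i]$ is antisymmetric, so $\sum_ib_i[x,b_i]$ lies in $\g\subset U(\g)$. Modulo terms of order at most $2$, we therefore have
\[
\sum_{i,j}b_ib_j[x,b_i][y,b_j]\equiv\sum_{i,j}b_i[b_j,[x,b_i]][y,b_j].
\]
The symbol of the right hand side, evaluated at $\zeta\in\g$, is $\langle\ad_\zeta^2x,\ad_\zeta y\rangle$. So $\rho(\nu(x,y))$ has order at most $3$, and its cubic symbol is $-2\langle\ad_\zeta^3x,y\rangle$.

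Choose a simple factor of $\g$ whose intersection with $\nil$ has dimension at least $2$, and let $\alpha$ be its highest root. This intersection is an irreducible $\g_0$-module. So $\beta=\alpha-\alpha_i$ is a root of $\nil$ for some simple root $\alpha_i$. Since $\alpha$ is long, $\langle\alpha_i,\alpha^\vee\rangle\leq 1$, and hence $\langle\alpha,\beta\rangle\neq0$.

Choose root vectors with $\langle x_\alpha,x_{-\alpha}\rangle=\langle x_\beta,x_{-\beta}\rangle=1$. Put $x=x_\alpha$, $y=x_\beta$, $f=x_{-\alpha}+x_{-\beta}$ and $\zeta=h+f$, with $h$ in the Cartan subalgebra. Since $[x,y]=0$, we have $\langle[x_{-\beta},x],[x_{-\alpha},y]\rangle=\langle\alpha,\beta\rangle$. This gives
\[
\langle\ad_f^2x,y\rangle=-2\langle\alpha,\beta\rangle,\qquad
\langle\ad_f\ad_h\ad_fx,y\rangle=-\langle\alpha,\beta\rangle(\alpha-\beta)(h).
\]
Because of the grading, only the three terms with two factors $\ad_f$ contribute to $\langle\ad_\zeta^3x,y\rangle$. Their sum is
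\[
\langle\ad_\zeta^3x,y\rangle=-3\langle\alpha,\beta\rangle(\alpha-\beta)(h),
\]
which is nonzero for suitable $h$.
\end{proof}

\subsection{They are not Lie relations}
Fix $x,y$ as in Lemma \ref{lem:cubic}, of weights $\alpha,\beta$. Let $M\subset U(\g)$ be the sum of the images of all equivariant maps $\g\to U(\g)$. It has two properties.
\begin{enumerate}
\item A Lie monomial with one entry in $M$ and all other entries in $\g$ lies in $M$.
\item $M$ contains no nonzero vector of weight $\alpha+\beta$. Indeed, $\g_2=0$, so $\alpha+\beta$ is not a weight of $\g$.
\end{enumerate}

Suppose that $C(X)$ has a commutative model, and let $\lie\subset R$ be given by Lemma \ref{lem:levi}. Choose an equivariant section of $\lie\to\mm/\mm^2=\g$, and lift it equivariantly to $T$. This gives elements
\[
t'_z=t_z+q_z+(\text{terms of length} \geq 3),\qquad z\in\g,
\]
with $q_z$ quadratic, whose images generate $\lie$.

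By \eqref{equ:rel}, the image of $[t'_x,t'_y]$ lies in $\lie\cap\mm^3=\lie^{(3)}$. So there is a combination $\ell(t')$ of Lie monomials of lengths $3$ and $4$ in the $t'_z$, such that $[t'_x,t'_y]-\ell(t')$ lies in the ideal generated by the relations \eqref{equ:rel}.

Let $I_0\subset T$ be the ideal generated by the quadratic parts of these relations. A relation multiplied by a generator lies in $I_0$, because tensors of length $5$ vanish in $T$. A linear combination of relations is determined by its quadratic part. Comparing quadratic parts, we obtain
\begin{equation}
\label{equ:ideal}
[t'_x,t'_y]-\ell(t')-\kappa'\nu(x,y)\in I_0.
\end{equation}

Let $\theta:\g\to U(\g)$ be the equivariant map $z\mapsto\rho(q_z)$. With central variables $\tau$ and $\varepsilon$, define a homomorphism
\[
\psi:T\to U(\g)[\tau,\varepsilon]/(\tau^5,\varepsilon^2),\qquad t_z\mapsto\tau(z+\varepsilon\,\theta z).
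\]
By equivariance, $[\psi(t_z),\psi(t_{z'})]=\tau^2([z,z']+2\varepsilon\,\theta[z,z'])$. Since $\nil$ is abelian, $\psi$ kills $I_0$. Moreover
\[
\psi(t'_z)=\tau z+(\tau\varepsilon+\tau^2)\,\theta z+\cdots,
\]
where the omitted terms are divisible by $\tau^2\varepsilon$ or $\tau^3$. Every coefficient is an equivariant function of $z$, and so lies in $M$.

Apply $\psi$ to \eqref{equ:ideal} and use property (1). The coefficients of $\tau^3\varepsilon$ and of $\tau^4$ give
\[
2[\theta x,\theta y]\in M,\qquad [\theta x,\theta y]-\kappa'\rho(\nu(x,y))\in M.
\]
Since $\kappa'\neq0$, it follows that $\rho(\nu(x,y))\in M$. This element has weight $\alpha+\beta$, so it vanishes by property (2). This contradicts Lemma \ref{lem:cubic}, and Theorem \ref{thm:herm} follows. \qed

\section{Application: Non-existence of $E_3$-structures}
\label{sec:appl}
By the solution of Deligne's conjecture, the cup product always extends to an $E_2$-structure. Our examples show that one cannot go further, even if one is willing to change that $E_2$-structure.

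\begin{cor}
Let $C$ be one of the following dg algebras:
\begin{enumerate}
\item $C(X)$, for $X$ as in Theorem \ref{thm:cover};
\item $C(X)$, for $X$ a Hermitian symmetric space of compact type other than a product of lines;
\item the Hochschild cochain algebra of the $15$-dimensional Beilinson algebra $\End_{\PP^2}(\OO\oplus\OO(1)\oplus\OO(2))$.
\end{enumerate}
Then $C$ is not formal, and it is not quasi-isomorphic to the $A_\infty$-algebra underlying any $E_3$-algebra.
\end{cor}
\begin{proof}
Beilinson's tilting equivalence \cite{beilinson} sends $\OO_\Delta$ to the diagonal bimodule. So the algebra in (3) is quasi-isomorphic to $C(\PP^2)$, and in all three cases $C$ has no commutative model. Its cohomology is graded commutative, so $C$ is not formal.

The map of real chain operads $E_1\to E_3$ is formal \cite{tw}, and on homology it factors through the commutative operad. Hence the $A_\infty$-algebra underlying an $E_3$-algebra over $\C$ has a commutative model.
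\end{proof}

\end{document}
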